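\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bX}{\bar X}
\newcommand{\bY}{\bar Y}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Uniqueness of radial solitary waves]{The sharp range of uniqueness for radial Schr\"odinger--Poisson solitary waves, and their relativistic counterparts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schr\"odinger--Poisson; Maxwell--Klein--Gordon; uniqueness; nondegeneracy; nonrelativistic limit}

\begin{document}

\begin{abstract}
We classify the positive radial solitary waves of the repulsive nonlinear Schr\"odinger--Poisson equations (NSP) with power $3\le p<6$ and arbitrary coupling. For $3<p<6$ there is exactly one. For $p=3$ there is exactly one below a critical coupling, and none at or above it. The range is sharp, since Ruiz found two such waves for every $2<p<3$ and small coupling. We also prove radial nondegeneracy. Consequently each of these waves is the nonrelativistic limit of a unique family of solitary waves of the nonlinear Maxwell--Klein--Gordon equations (NMKG).
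\end{abstract}

\maketitle

\section{Introduction}

A self-interacting scalar field $\varphi$ of mass $m>0$ and charge $q>0$, coupled to its own electromagnetic field, obeys
\begin{equation}\tag{NMKG}
D_\alpha D^\alpha\varphi=(mc)^2\varphi-|\varphi|^{p-2}\varphi,\qquad
\partial^\beta F_{\alpha\beta}=\frac qc\,\mathrm{Im}\big(\varphi\overline{D_\alpha\varphi}\big)\qquad\text{in }\R^{1+3},
\end{equation}
where $c$ is the speed of light. An electrostatic solitary wave $\varphi=e^{i(mc^2-\mu)t}u(x)$, $0<\mu<mc^2$, with electric potential $\Phi$ solves
\begin{equation}\label{kgm}
\left\{\begin{aligned}
&-\Delta u+\Big(2m\mu-\frac{\mu^2}{c^2}-2q\Big(m-\frac{\mu}{c^2}\Big)\Phi-\frac{q^2}{c^2}\Phi^2\Big)u=|u|^{p-2}u,\\
&-\Delta\Phi+\frac{q^2}{c^2}u^2\Phi=-q\Big(m-\frac\mu{c^2}\Big)u^2
\end{aligned}\right.\qquad\text{in }\R^3 .
\end{equation}
The second equation determines $\Phi=\Phi_u\in D^{1,2}(\R^3)$ from $u\in H^1(\R^3)$. Letting $c\to\infty$ gives the equation for the standing waves of NSP,
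\begin{equation}\label{nsp}
-\Delta u+2m\mu u+2q^2m^2\phi_u u=|u|^{p-2}u,\qquad \phi_u=\frac1{4\pi|x|}*u^2 .
\end{equation}
A rescaling turns \eqref{nsp} into
\begin{equation}\label{sp}
-\Delta u+u+\lambda\phi_uu=|u|^{p-2}u\quad\text{in }\R^3,\qquad \lambda=2q^2m^2(2m\mu)^{\frac{2(3-p)}{p-2}} .
\end{equation}

The existence theory for \eqref{kgm} goes back to Benci--Fortunato \cite{BF} and D'Aprile--Mugnai \cite{DM}; see also \cite{APP}. For \eqref{sp}, Ruiz \cite{R} discovered that $p=3$ separates two regimes:
\begin{enumerate}[(R1)]
\item if $3<p<6$, there is a positive radial solution for every $\lambda>0$;
\item if $2<p\le3$, there is no nontrivial solution for $\lambda\ge1/4$;
\item if $2<p<3$, there are at least two positive radial solutions for small $\lambda>0$.
\end{enumerate}
Much less is known about uniqueness. For $\lambda=0$ it is Kwong's theorem \cite{K}. For small $\lambda$, Colin and Watanabe \cite{CW} proved uniqueness of the ground state; see \cite{GPV} for a related result at small mass. The methods available for an attractive Coulomb term \cite{L1,Luo} rely on its sign. We know of no published uniqueness result for \eqref{sp} at arbitrary coupling.

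Jin and Seok \cite{JS} asked whether each positive solution of \eqref{nsp} is a limit of positive solutions of \eqref{kgm}. For $3<p<6$ they proved that ground states of \eqref{kgm} converge, along subsequences and after translations, to some ground state of \eqref{nsp}. For $2<p<3$ and small $q$ they approximated the two solutions in (R3). To reach a \emph{prescribed} solution at arbitrary coupling, one needs to answer the following.

\medskip\noindent
{\bf Question:} How many positive radial solutions does \eqref{sp} have when $p\ge3$, and are they nondegenerate?
\medskip

We answer it completely. Let $H^1_r$ be the radial subspace of $H^1=H^1(\R^3)$. All solutions are understood to lie in $H^1$.

\begin{thm}[Uniqueness and nondegeneracy]\label{main1}
Let $3\le p<6$.
\begin{enumerate}[$(i)$]
\item If $p>3$, then \eqref{sp} has exactly one positive radial solution for every $\lambda>0$.
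\item If $p=3$, there is $\lambda_*\in(0,1/4]$ such that \eqref{sp} has exactly one positive radial solution for $0<\lambda<\lambda_*$, and none for $\lambda\ge\lambda_*$.
\item The solution is nondegenerate in $H^1_r$, has Morse index one in $H^1_r$, and is a $C^1$ function of $\lambda$.
\end{enumerate}
\end{thm}

By (R3), uniqueness fails for every $p\in(2,3)$. Next, call a solution a \emph{radial ground state} if it has least action among nontrivial radial solutions.

\begin{thm}[Correspondence of solitary waves]\label{main2}
Fix $m,q,\mu>0$ and $3\le p<6$, and let $u_\infty$ be a positive radial solution of \eqref{nsp}.
\begin{enumerate}[$(i)$]
\item For large $c$, \eqref{kgm} has a positive radial solution $u_c$ with $\|u_c-u_\infty\|_{H^1}=O(c^{-2})$.
\item Given $C>0$, if $c$ is large then every positive radial solution of \eqref{kgm} with $H^1$ norm at most $C$ equals $u_c$.
\item If $p>3$ and $c$ is large, then $\pm u_c$ are the only radial ground states of \eqref{kgm}.
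\end{enumerate}
\end{thm}

These results concern radial solutions. We do not decide whether the ground states of \eqref{sp} among all solutions are radial.

Our starting point is the generalized Pohozaev function $J$ of Yanagida \cite{Y} and Shioji--Watanabe \cite{SW}. For $p\ge7/2$ a short argument gives $J>0$, and then the nonlocal part of the linearized operator can be discarded. The real difficulty is the range $3\le p<7/2$, which contains all the mass-subcritical exponents in Theorem \ref{main1}. There the argument for $J>0$ breaks down, and we proceed as follows.
\begin{enumerate}[1.]
\item We use the Poisson equation to bound $J$ from below pointwise (Proposition \ref{key}).
\item We deduce that $-ru'/u$ is increasing and that $u/(1+\lambda\phi_u)$ is nonincreasing. The main point is to exclude a second hump of $ru$. Step 1 forces such a hump to carry little charge compared with the charge it encloses, whereas a Sturm comparison forces it to carry more.
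\item We write the full linearized form in terms of the enclosed charge. It becomes a fourth order form, and the two monotonicity properties allow us to factor it by two Picone identities. The functions $\beta u+ru'$ used in this step are those of Kwong \cite{K}.
\item We continue every solution down to $\lambda=0$.
\end{enumerate}

Section \ref{prel} sets up the ODE system and carries out Step 1. Section \ref{mono} contains Step 2, and Section \ref{nondeg} proves nondegeneracy. The two theorems are proved in Section \ref{final}. Three basic estimates are collected in the Appendix. All decimal constants come from elementary inequalities, and no computer assistance is needed.

\section{Preliminaries}\label{prel}

\subsection{Variational setting}
Solutions of \eqref{sp} are the critical points of
\[
I_\lambda(u)=\int_{\R^3}\frac12|\nabla u|^2+\frac12u^2+\frac\lambda4\phi_uu^2-\frac1p|u|^p\,dx .
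\]
By the Nehari and Pohozaev identities \cite{R}, every solution satisfies
\begin{equation}\label{energy}
\frac{5p-12}2I_\lambda(u)=\int_{\R^3}(p-3)|\nabla u|^2+\frac{p-2}2u^2\,dx .
\end{equation}
For $3<p<6$, Ruiz \cite{R} minimizes $I_\lambda$ on a manifold in $H^1_r$ which contains all nontrivial radial solutions and is invariant under $u\mapsto|u|$. He shows that minimizers exist and are solutions. By the strong maximum principle, radial ground states therefore have one sign.

\subsection{The radial system}
Until the end of Section \ref{nondeg}, and in the Appendix, $u$ is a positive radial solution of \eqref{sp} with $\lambda>0$ and $3\le p<6$. Put
\[
n=p-2,\quad W=u^n,\quad \rho=\lambda u^2,\quad V=1+\lambda\phi_u,\quad Z(r)=\int_0^rt^2\rho\,dt,\quad G=rV .
\]
Then $\Delta u=(V-W)u$ and $Z=-r^2V'$. Moreover
\begin{equation}\label{G}
G'=1+\int_r^\infty t\rho\,dt,\qquad rG'=G-Z,
\end{equation}
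so $G$ is increasing and concave. The functions $u$ and $V$ are real analytic in $r$. Also $u'/u\to-1$ as $r\to\infty$, so $u$ and $u'$ decay exponentially. We use the variables
\[
\theta=-\frac{ru'}u,\quad X=r^2W,\quad Y=r^2V,\quad y=\frac ZG\in(0,1),\quad g=\frac{r^3\rho}Z,\quad z=\frac XY,
\]
and write $\bX=nX$, $\bY=nY$. With a dot for $r\frac d{dr}$,
\begin{equation}\label{ode}
\begin{gathered}
\dot\theta=\theta^2-\theta+X-Y,\qquad \dot X=(2-n\theta)X,\qquad \dot Y=(2-y)Y,\\
\dot y=y(g+y-1),\qquad \dot g=g(3-2\theta-g).
\end{gathered}
\end{equation}
As $r\to0$ we have $\theta,X,Y,y\to0$ and $g\to3$. As $r\to\infty$ we have $\theta/r\to1$. Finally, note that
\begin{equation}\label{ell}
gy=\frac{r^2\rho}V=\ell\,z^{2/n}\,\bY,\qquad\text{where}\quad \ell=\frac\lambda nV^{\frac2n-2}.
\end{equation}
The function $\ell$ is nondecreasing in $r$ precisely because $p\ge3$.

\subsection{A lower bound for the Pohozaev function}
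Set
\[
\sigma=\frac4{n+4},\qquad \gamma=2\sigma-1,\qquad a=2-2\gamma=\frac{4n}{n+4},\qquad c_0=\sigma\gamma(1-\gamma)<\frac15 .
\]
In our variables the function of \cite{SW} is $J=r^{1-\gamma}\rho\,j$, where
\begin{equation}\label{j}
j=\theta^2-2\sigma\theta+\sigma\gamma+\frac2pX-Y=\dot\theta-\frac npX-\gamma(\theta-\sigma).
\end{equation}
From \eqref{ode} and $3-\gamma=p\sigma$ we get
\begin{equation}\label{J}
J'=r^{-\gamma}\rho\,\big(c_0-(a-y)Y\big),\qquad J(0)=J(\infty)=0 .
\end{equation}
The next proof symmetrizes the Coulomb interaction, in the spirit of the Benguria--Lieb argument \cite{L2}.

\begin{prop}\label{key}
Let $b=c_0+\big(\frac{1+y}2-a\big)Y$. For every $r>0$,
\[
j\ge-\frac{(1-y)\,b_+}{gy}.
\]
\end{prop}

\begin{proof}
Let $d\kappa=t^{1-\gamma}\rho(t)\,dt$ on $(r,\infty)$. By \eqref{J}, $J(r)=\int(aG-Z-c_0/t)\,d\kappa$. By \eqref{G} we have $\kappa((s,\infty))\le s^{-\gamma}G'(s)$, so Fubini's theorem gives
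\[
\int\big(Z-Z(r)\big)\,d\kappa=\int_r^\infty s^2\rho(s)\,\kappa((s,\infty))\,ds\le\int(G-Z)\,d\kappa .
\]
Thus $\int Z\,d\kappa\le\frac12\int(G+Z(r))\,d\kappa$. Since $a>\frac12$ and $G$ is increasing,
\[
J(r)\ge\Big(\big(a-\tfrac12\big)G(r)-\tfrac12Z(r)-\frac{c_0}r\Big)\kappa((r,\infty))\ge-b_+r^{-1-\gamma}G'(r).
\]
It remains to use $G'=(1-y)V$ and \eqref{ell}.
\end{proof}

We record some consequences for $1\le n\le\frac32$. In this range $\frac8{11}\le\sigma\le\frac45$ and $a-\frac12\ge\frac3{10}n$. Hence
\begin{equation}\label{b}
b\le\tfrac15+\big(\tfrac y2-\tfrac3{10}\big)Y\qquad\text{and}\qquad b\le\tfrac15+\big(\tfrac y2-\tfrac3{10}\big)\bY .
\end{equation}
In particular,
\begin{equation}\label{ylarge}
J<0\quad\Longrightarrow\quad y>\frac35-\frac2{5\bY}.
\end{equation}
For $\bY\ge\frac45$ we have $(1-y)\big(2+(5y-3)\bY\big)\le0.3\,y\,(\bY+6)$. Indeed, both sides are affine in $\bY$. Comparing the slopes and the values at $\bY=\frac45$ leads to $5y^2-7.7y+3$ and $4y^2-2.36y+0.4$, which have negative discriminants. As $p\le\frac72$, Proposition \ref{key} yields
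\begin{equation}\label{main}
p\dot\theta\ge\bX+p\gamma(\theta-\sigma)-\frac{\bY+6}{9g}\qquad\text{whenever }\bY\ge\frac45 .
\end{equation}
Finally, $\gamma\sigma\le0.48$ and $\gamma(1-\sigma)\ge0.12$. Also $p\gamma=6-n-\frac{16}{n+4}$ is concave in $n$, and $1.5\le p\gamma\le1.8-0.36(n-1)$. Therefore
\begin{equation}\label{lin}
\begin{aligned}
&\min\{3\gamma(\theta-\sigma),\,p\gamma(\theta-\sigma)\}\ge1.8\,\theta-1.44&&\text{for }0\le\theta\le1,\\
&p\gamma(\theta-\sigma)\ge0.36+1.5(\theta-1)&&\text{for }\theta\ge1 .
\end{aligned}
\end{equation}

\section{Monotonicity of positive solutions for $3\le p\le 7/2$}\label{mono}

In this section $1\le n\le\frac32$. Our goal is the following.

\begin{prop}\label{monotone}
We have $\dot\theta>0$ and $\theta\ge y$ on $(0,\infty)$.
\end{prop}

Let $r_0=\inf\{r>0\mid\theta(r)>0\}$. By analyticity, $\dot\theta>0$ just to the right of $r_0$. Let $r_1\le\infty$ be the first zero of $\dot\theta$ in $(r_0,\infty)$. For $t\le r\le r_1$ we have $\rho(t)\le\rho(r)(r/t)^{2\theta_+(r)}$, so
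\begin{equation}\label{glow}
g\ge3-2\theta_+\qquad\text{on }(0,r_1].
\end{equation}
At any zero of $\dot\theta$ we have $Y=X+\theta(\theta-1)$ and
\begin{equation}\label{crit}
\ddot\theta=2\theta(1-\theta)-\theta\bX+yY=-(2-y)\theta(\theta-1)-(n\theta-y)X .
\end{equation}

\begin{lem}\label{first}
If $r_1<\infty$, then $\theta(r_1)>\frac54$ and $Y(r_1)\ge\frac32$.
\end{lem}

\begin{proof}
On $(r_0,r_1]$, as long as $\theta\le1$, we have
\begin{equation}\label{Xlow}
X\ge\tfrac32\,\theta(2-\theta).
\end{equation}
Indeed, this is strict just after $r_0$; if $r_0=0$, use $\theta/X\to\frac13(1-1/z(0))$. At a point of equality, $\dot\theta<2\theta-\frac12\theta^2$ and so $\dot X-3(1-\theta)\dot\theta\ge\frac34\theta^3>0$.

Suppose $\theta\le1$ at $r_1$. Since $\ddot\theta\le0$ there, \eqref{crit} gives $\bX\ge2(1-\theta)$. Together with \eqref{Xlow},
\[
\bX\ge\bY\ge\max\big\{n\theta(2-\tfrac12\theta),\,(2-n\theta)(1-\theta)\big\}>\tfrac45
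\]
(use the first entry if $n\theta\ge0.46$, and the second otherwise). Now \eqref{main} and \eqref{lin} give
\[
0\ge\bX+1.8\,\theta-1.44-\frac{\bX+6}{9g}.
\]
If $\theta\le\frac12$, then $g\ge2$ and $\bX\ge2(1-\theta)$, so the right side is at least $0.11-0.09\,\theta>0$. If $\frac12\le\theta\le1$, then $1/g\le\theta$ and $\bX\ge\frac98$, so it is at least $\theta-0.32>0$. Both cases are impossible.

Thus $\theta$ passes the value $1$ before $r_1$. By \eqref{Xlow} and \eqref{ode}, $X\ge\frac32$ on the part of $(r_0,r_1]$ where $1\le\theta\le\frac43$. If $\theta(r_1)\le\frac54$, then $g\ge\frac12$ and $\bY\le\bX+0.47$ at $r_1$. Then \eqref{main} gives $0\ge\frac79\bX-1.08>0$, which is absurd.

Let $\psi=X+\theta^2-\theta=Y+\dot\theta$. If $\theta(r_1)\le\frac43$, then $Y(r_1)\ge X(r_1)\ge\frac32$. Otherwise $\psi>1.9$ when $\theta=\frac43$. If $Y(r_1)<\frac32$, then $\psi$ later takes the value $1.8$ for a first time. At that point $\dot\theta>0.3$, and
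\[
\dot\psi=(2\theta-1)\dot\theta+(2-n\theta)X>0.5-\big(\tfrac32\theta-2\big)(1.8+\theta-\theta^2)>0,
\]
because the last product is below $0.35$ for $\theta\ge\frac43$. This is a contradiction.
\end{proof}

\begin{lem}\label{nu}
We have $\theta\ge y$ on $(0,r_1)$. In particular $r_0=0$.
\end{lem}

\begin{proof}
The function $\nu=\theta-y$ vanishes at $r=0$ and is positive when $\theta\ge1$. If the lemma fails, then $\nu$ has a negative local minimum in $(0,r_1)$. At this point $\dot\theta=\dot y$, and \eqref{ode} gives
\begin{equation}\label{XY}
X-Y=gy+\nu(1-\theta-y),\qquad 0\le\ddot\nu=\nu B-(n\theta-y)X,
\end{equation}
where $B=2\dot y+2gy+(2-y)(1-\theta-y)$.

\smallskip\noindent{\bf Case 1: $0\le\theta<y$.} By \eqref{XY}, $X\ge B$ and $Y-Y_B=X-B$, where
\[
Y_B=3gy-2y(1-y)+(2-\theta)(1-\theta-y)\le3gy+2(1-y)^2 .
\]
By \eqref{glow}, $Y_B\ge5y(1-\theta)+2y^2+(1-\theta)(2-\theta)\ge2$. So \eqref{b} gives $b\le(\frac y2-\frac15)Y$. Using Proposition \ref{key}, \eqref{lin} and $n/p\ge\frac13$, we obtain
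\[
X\le3\dot y+1.44-1.8\,\theta+\varepsilon Y,\qquad\varepsilon=\frac{3(1-y)(5y-2)_+}{10\,gy}<1 .
\]
This inequality therefore holds with $(B,Y_B)$ in place of $(X,Y)$. We have
\[
B-3\dot y=gy+2(1-y)-(2-y)\theta\ge(1-\theta)(2+y).
\]
If $y\ge0.4$, then $gy\ge0.88$ and hence $Y_B\le3.82\,gy$. Using $\theta<y$, we arrive at
\[
0.56+0.8y-y^2\le1.15\,(1-y)(5y-2)_+ .
\]
This is false on $(0,1)$: the left side is positive, and $4.75y^2-7.25y+2.86$ has negative discriminant.

\smallskip\noindent{\bf Case 2: $\theta<0$.} The point lies in $(0,r_0)$, where $\vartheta=-\theta\ge0$ and $W-V$ is increasing. On this interval $\psi=2\vartheta-\dot\vartheta$ satisfies
\[
\dot\psi+(1+2\vartheta)\psi=2\vartheta^2+r^3(W-V)'\ge0 .
\]
So $ru^2\psi$ is nondecreasing, and $\dot\vartheta\le2\vartheta$. It follows that
\[
g\ge\tfrac52+\tfrac32\vartheta,
\]
since this is strict at $r=0$, and equality would give $\dot g=\frac14(5+3\vartheta)(1+\vartheta)>3\vartheta\ge\frac32\dot\vartheta$.

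At the minimum point, $B\ge y(4g-2)\ge4y(y+n\vartheta)$. Hence \eqref{XY} gives
\[
\bX\ge B+\frac{(n-1)yB}{y+n\vartheta}\ge B_1:=B+4(n-1)y^2,\qquad 2\le B-\tfrac32gy\le\bY\le\bX+\tfrac32\vartheta(1+\vartheta).
\]
Insert the last upper bound in \eqref{main}. The resulting inequality persists when $\bX$ is lowered to $B_1$, and $B_1\le4gy+2+2\vartheta$. Thus
\[
B_1-p\dot y-p\gamma(\sigma+\vartheta)\le\frac{4y}9+\frac{8+3.5\vartheta+1.5\vartheta^2}{9g}\le\frac{4y+3.2+\vartheta}9 .
\]
On the other hand, $B-p\dot y=(2-n)gy+ny(1-y)+(2-y)(1-y+\vartheta)$. So the left side is at least
\[
0.56+\tfrac y2+(n-1)\big(3y^2-\tfrac32y\big)+\big[0.2+\tfrac y2-(n-1)(\tfrac32y-0.36)\big]\vartheta\ \ge\ 0.46+\tfrac y2+0.13\,\vartheta .
\]
This is a contradiction.
\end{proof}

Next we show that $\theta$ can only turn back if the coupling is strong. Let $M(y)=\frac13(1+y+y^2)$.

\begin{lem}\label{strong}
If $r_1<\infty$, then $\ell>\frac1{39}$ on $[r_1,\infty)$.
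\end{lem}

\begin{proof}
{\bf Step 1.} $\bX<12$ on $(0,r_1]$.

On this interval $Y\le X+\theta(\theta-1)$. We claim that
\begin{equation}\label{speed}
p\dot\theta\ge\tfrac{15}{16}(\bX-2)
\end{equation}
if $\theta\le1$ and $2\le\bX\le12$, and also if $1\le\theta\le\frac2n$ and $10\le\bX\le12$. For $\bY<\frac45$ this follows from $\dot\theta\ge X-Y-\frac14$, so we may use \eqref{main}. In the first case $1/g\le\frac13(1+2\theta)$, and we get $p\dot\theta\ge\frac{26}{27}\bX-1.67$. In the second case put $\varepsilon=\theta-1\in[0,1]$. Then $\bY\le\bX+2\varepsilon$ and $1/z\le1+0.2\varepsilon$, so Lemma \ref{core} gives $1/g\le1.2+0.64\varepsilon$. Hence $(\bY+6)/(9g)\le2.4+1.7\varepsilon$ and $p\dot\theta\ge\bX-2.24$. This proves the claim.

Suppose $\bX$ reaches $12$ in $(0,r_1]$. Up to the first such point, $\theta\le\frac2n$ and $\bX$ increases. Let $\Lambda(x)=x-2-2\log\frac x2$. Wherever \eqref{speed} holds,
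\[
r\frac d{dr}\Lambda(\bX)=(\bX-2)(2-n\theta)\le\tfrac{16}{15}\,p\,(2-n\theta)\dot\theta .
\]
The integral of $p(2-n\theta)$ is at most $6$ over $[0,\frac2n]$ and at most $\frac32$ over $[1,\frac2n]$. If $\theta\le1$ when $\bX=10$, we get $\Lambda(12)\le6.4$. Otherwise $\Lambda(12)\le\Lambda(10)+1.6<6.4$. But $\Lambda(12)>6.41$.

\smallskip\noindent{\bf Step 2.} By \eqref{j} and Lemma \ref{first}, $J(r_1)<0$. So \eqref{ylarge} holds at $r_1$. By \eqref{ell} and Lemma \ref{core}, at every point
\begin{equation}\label{yup}
y\le\ell\,\big(M(y)\bY+2\theta_+z^{\frac2n-1}\big).
\end{equation}
We also use $\theta\le1+\sqrt Y$ from Lemma \ref{tail}, and the fact that $y/(C_1M(y)+C_2)$ increases on $(0,1)$ for $C_1,C_2>0$.

Suppose first that $\bY(r_1)\le18$. Since $z(r_1)<1$ and $M(\frac35)<0.654$, we have at $r_1$
\[
\ell\ge\frac{0.6-0.4/\bY}{0.654\,\bY+2+2\sqrt{\bY}}\ge\frac{0.6-0.4/\bY}{0.89\,\bY+6.25}>\frac1{39}.
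\]
The numerator is concave, so it suffices to check the last inequality at $\bY=\frac32$ and $\bY=18$.

Now suppose that $\bY(r_1)>18$, and let $r_e<r_1$ be the point where $\bY=18$. At $r_e$, Step 1 gives $z\le\frac23$ and $\theta^2-\theta\ge Y-X\ge4$. Hence $2.56\le\theta\le5.25$. Since $\theta$ increases on $(r_e,r_1)$, we have $Z(r_1)-Z(r_e)\le r_e^3\rho(r_e)/(2\theta(r_e)-3)$. Divide by $G(r_e)$ and use \eqref{ell} and \eqref{yup}. Then $\bar y=\max\{y(r_e),y(r_1)\}$ satisfies, with $\ell$ and $\theta$ evaluated at $r_e$,
\[
\bar y\le\ell\Big(18M(\bar y)+2\theta\big(\tfrac23\big)^{1/3}+\frac{18\,(2/3)^{4/3}}{2\theta-3}\Big)\le\ell\,\big(18M(\bar y)+10.6\big).
\]
The second inequality follows from convexity in $\theta$. As $\bar y>\frac{26}{45}$, we get $\ell(r_e)>0.026>\frac1{39}$. In both cases the lemma follows because $\ell$ is nondecreasing.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{monotone}]
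By Lemma \ref{nu} it suffices to show that $r_1=\infty$. Suppose $r_1<\infty$.

\smallskip\noindent{\bf Step 1.} The last hump.

By \eqref{crit}, every critical point of $\theta$ with $\theta\ge1$ is a strict local maximum. Since $\theta\to\infty$, it follows that $\theta$ drops below $1$ after $r_1$. Let $(r_d,R)$ be the last maximal interval on which $\theta<1$. Then $ru$ increases on $(r_d,R)$ and decreases on $(R,\infty)$. Moreover $X<Y$ at $r_d$ and $X>Y$ at $R$. Let $r_a$ be the first point of $(r_d,R)$ where $X=Y$.

While $\theta\ge1$ we have $\dot\theta\ge-Y\ge-\dot Y$, so $Y(r_d)\ge\frac74$ by Lemma \ref{first}. Beyond $r_d$ we have $\dot\theta\ge-Y-\frac14\ge-\frac87\dot Y$. Therefore
\begin{equation}\label{Ylow}
Y\ge\tfrac74+\tfrac78(1-\theta)\qquad\text{on }[r_d,r_a].
\end{equation}
We claim that $\theta(r_a)<0$. Otherwise, at $r_a$ we have $\dot\theta=\theta^2-\theta\le0$, and $1/g\le1+2\theta/\bY$ by Lemma \ref{core}. Then \eqref{main} gives $0\ge\frac89\bY-2.11+0.81\,\theta$, contradicting \eqref{Ylow}.

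\smallskip\noindent{\bf Step 2.} At $r_a$ we have $y>\frac35-\frac2{5\bY}$.

Write $y_a,Y_a$ for the values at $r_a$. We may assume $y_a\le\frac35$. Let $r'$ be the last zero of $\theta$ before $r_a$. On $[r',r_a]$ the function $\rho$ increases, and $Y>2.6$ by \eqref{Ylow}. By \eqref{j}, $j(r')\le0.48-\frac13Y(r')<0$.

For $r\in[r',r_a]$ put $x=r/r_a$. Since $Z$ increases and $G'$ decreases, $yY\le xy_aY_a$ and $(1-y)Y\ge x^2(1-y_a)Y_a$. Using $c_0\le Y/13$ and $a\ge\frac45$ in \eqref{J}, we find
\[
J'\le\frac{Y_a}{65}\,r^{-\gamma}\rho\,x\,\big(18y_a-47(1-y_a)x\big).
\]
Extended by zero below $r'$, the weight $r^{-\gamma}\rho\,x$ is $x^{2/5}$ times a nondecreasing function. So the mean of $x$ for this weight is at least $\frac7{12}$. Since $18\cdot\frac35<47\cdot\frac25\cdot\frac7{12}$, we get $J(r_a)<J(r')<0$. Now apply \eqref{ylarge}.

\smallskip\noindent{\bf Step 3.} The hump carries too much charge.

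All quantities are now evaluated at $r_a$, where $\bY>2.6$. Let $K$ be as in Lemma \ref{tail}, so that $gyK\le1-y$. Lemma \ref{core} gives $g\ge1/M(y)$. Lemma \ref{strong} and \eqref{ell} give $gy>\bY/39$. By Step 2,
\begin{equation}\label{Kup}
K\le\frac{1-y^3}{3y}\le0.436+\frac{0.64}{\bY}\qquad\text{and}\qquad \bY K\le39\Big(\frac25+\frac2{5\bY}\Big).
\end{equation}
Here we used that $(1-y^3)/(3y)$ is decreasing and convex, and checked the bound at $1/\bY=0$ and $1/\bY=1/2.6$.

If $\bY\le36$, put $x=\sqrt{\bY}\in[1.6,6]$. Lemma \ref{hump} and \eqref{Kup} give
\[
1\le(1+0.19x)(0.436+0.64x^{-2}).
\]
The right side is convex in $x$ and is below $0.98$ at both endpoints, so this is impossible. If $\bY\ge36$, Lemma \ref{hump} gives $\bY K\ge36/2.14>16.8$, while \eqref{Kup} gives $\bY K<16.1$. Hence $r_1=\infty$.
\end{proof}

\section{Nondegeneracy}\label{nondeg}

Let $w=r^2\rho$. For $h=uk\in H^1_r$ put $F(r)=\int_0^rwk\,dt$. Using the equation for $u$, we have
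\[
\frac\lambda{4\pi}I_\lambda''(u)[h,h]=Q(k):=\int_0^\infty wk'^2-nWwk^2+\frac{2F^2}{r^2}\,dr .
\]

\begin{prop}\label{index}
For $3\le p<6$, the form $I_\lambda''(u)$ on $H^1_r$ has Morse index one and trivial kernel.
\end{prop}

For $\beta\in\R$ define
\[
k_\beta=\beta-\theta,\qquad F_\beta=\int_0^rwk_\beta\,dt,\qquad \chi_\beta=2V+rV'-(2-n\beta)W .
\]
An integration by parts gives $F_\beta=Z(\beta-\Theta)$, where $\Theta=Z^{-1}\int_0^rw\theta\,dt=\frac12(3-g)$. By \eqref{ode} and $\Delta V=-\rho$,
\begin{equation}\label{kbeta}
(wk_\beta')'=w(\chi_\beta-nWk_\beta),\qquad
E_\beta:=\chi_\beta'+\frac{2F_\beta}{r^2}=\frac Z{r^2}\big((2-n\beta)A-(4-2\beta)\big),
\end{equation}
where $A=-r^2W'/Z$. Since $\chi_\beta(\infty)=2$ and $F_2(\infty)=\frac12Z(\infty)$,
\[
Q(k_2)=-Z(\infty)+\int_0^\infty F_2E_2\,dr=-Z(\infty)-2(n-1)\Big(2-\frac3p\Big)\int_0^\infty wW\,dr<0 .
\]
So it suffices to find a hyperplane of $H^1_r$ on which the form is positive. Indeed, a second negative direction, or a kernel element, would give a plane on which it is nonpositive.

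\begin{proof}[\bf Proof of Proposition \ref{index} for $3\le p\le7/2$]
{\bf Step 1.} The choice of the hyperplane.

By Proposition \ref{monotone}, $u$ is decreasing and $V/u$ is nondecreasing. Now
\[
A=\frac{nu^{n-1}}{\lambda Z}\int_0^rw\Big(u^{n-1}-\frac Vu\Big)dt ,
\]
and a running average of a nonincreasing function is nonincreasing. So $A$ is nonincreasing. Being positive, analytic and tending to $0$, it is strictly decreasing. Since $\theta$ is strictly increasing, $\Theta$ increases strictly from $0$ to $\frac32$, and
\[
\Psi_0:=Z(\theta-\Theta)=F_\beta-k_\beta Z>0,\qquad \Psi_0'=\theta'Z .
\]
Define
\[
H=w\theta'+Z\chi_\beta-nWF_\beta ,
\]
which does not depend on $\beta$. By \eqref{kbeta}, $H'=Z\chi_\beta'-nW'F_\beta$. Evaluating this with $\beta=\Theta(r)$ gives $H'(r)=Z(r)E_{\Theta(r)}(r)$. Thus $H'$ has the sign of
\[
A\,\frac{2-n\Theta}{4-2\Theta}-1 .
\]
Because $n\ge1$, the first term is strictly decreasing while it is positive, and it tends to $0$. Also $H(0)=0$ and $H(\infty)=2Z(\infty)>0$. It follows that $H'$ changes sign at exactly one point $r_*$, from positive to negative, and that $H>0$ on $(0,\infty)$.

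From now on fix $\beta=\Theta(r_*)\in(0,\frac2n)$. Then $F_\beta$ and $E_\beta$ are both positive on $(0,r_*)$ and both negative on $(r_*,\infty)$. The zero of $F_\beta$ at $r_*$ is simple. We shall prove that
\begin{equation}\label{Qlow}
Q(k)\ge\int_0^\infty\frac{E_\beta}{F_\beta}F^2\,dr\qquad\text{whenever }F(r_*)=0 .
\end{equation}
The right side is positive unless $k=0$, so this will finish the proof.

\smallskip\noindent{\bf Step 2.} The factorization.

By density and Fatou's lemma, we may assume that $k$ is a smooth radial function with compact support. Then $\eta=F/F_\beta$ is smooth on $[0,\infty)$. Put
\[
\Psi=kF_\beta-k_\beta F=\frac{F_\beta^2\eta'}w,\qquad P=\frac w{F_\beta^2},\qquad U=nW-\frac{2w\theta'}{F_\beta}.
\]
We have $k=k_\beta\eta+\Psi/F_\beta$ and $k'=k_\beta'\eta+\Psi'/F_\beta$. Expanding and using \eqref{kbeta},
\[
wk'^2-nWwk^2+\frac{2F^2}{r^2}=P(\Psi'^2-U\Psi^2)+\frac{E_\beta}{F_\beta}F^2+T_1',
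\]
where $T_1=wk_\beta k_\beta'\eta^2+2k_\beta'F_\beta\eta\eta'-\chi_\beta F_\beta\eta^2$. Next, \eqref{kbeta} and $\Psi_0'=\theta'Z$ give
\[
-(P\Psi_0')'-PU\Psi_0=P\,(Z\chi_\beta-nWF_\beta+w\theta')=PH .
\]
Hence, by Picone's identity,
\[
P(\Psi'^2-U\Psi^2)=P\Psi_0^2\Big[\Big(\frac\Psi{\Psi_0}\Big)'\Big]^2+\frac{PH}{\Psi_0}\Psi^2+T_2',\qquad T_2=\frac{P\Psi_0'\Psi^2}{\Psi_0}.
\]
The first two terms on the right are nonnegative.

It remains to examine $T_1$ and $T_2$. Near $r_*$ we have $\Psi=O((r-r_*)^2)$, so both are smooth there. Near $0$ we have $\Psi=O(r^5)$, and $\Psi_0$ is of exact order $r^5$ because $\theta\ge y$. So both vanish at $0$. At infinity $w$ and $\eta'$ decay exponentially, while $\theta$ and $\theta'$ grow at most polynomially. Hence $T_2\to0$ and $T_1\to-2F_\beta(\infty)\eta(\infty)^2\ge0$. Integrating, we obtain \eqref{Qlow}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{index} for $7/2\le p<6$]
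Here $\delta=a-1\ge\frac1{11}$. Put $\Gamma=(a-y)Y$ and $x=1-y$. By \eqref{ode} and Lemma \ref{tail},
\[
\frac{\dot\Gamma}Y=\delta+(\delta+2)x-gy\ge\delta+\frac x4-Yx .
\]
Where $\Gamma=c_0$ we have $Y=c_0/(\delta+x)$. The right side is then positive, because $(\delta+\frac x4)(\delta+x)\ge\frac94\delta x>c_0x$. So $\Gamma$ crosses $c_0$ only once, and \eqref{J} gives $J>0$.

The rest is the linearized form of the argument of \cite{Y,SW}. Let $k$ solve $(wk')'=-nWwk$ with $k(0)=1$, $k'(0)=0$. By \eqref{ode},
\[
T=r^{1-\gamma}\rho\Big((\sigma-\theta)\dot k+\frac npXk\Big)\qquad\text{satisfies}\qquad T'=-k'J,\quad T(0)=0 .
\]
We have $k'<0$ near $0$. At a first zero of $k'$ we would have $T>0$, hence $k>0$ up to that point. The equation for $k$ would then give $k'<0$ there, which is absurd. So $k'<0$ everywhere, and $uk$ has at most one zero. Also $uk\notin H^1$, since otherwise it would decay exponentially and the positive increasing function $T$ would tend to $0$.

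Now $uk$ is the regular solution of $Lh=0$, where $L=-\Delta+V-(p-1)W$. By Sturm's oscillation theorem, $L$ has at most one nonpositive eigenvalue on radial functions. Its essential spectrum is $[1,\infty)$, so $L$ is positive on a hyperplane. The same is true of $I_\lambda''(u)\ge L$.
\end{proof}

\section{Uniqueness and the nonrelativistic limit}\label{final}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
Consider the $C^1$ map
\[
\mathcal F(\lambda,u)=u-(1-\Delta)^{-1}\big(u_+^{p-1}-\lambda\phi_uu\big)
\]
from $\R\times H^1_r$ to $H^1_r$. For $\lambda\ge0$ its nontrivial zeros are the positive radial solutions of \eqref{sp}. The derivative $\partial_u\mathcal F$ is a compact perturbation of the identity. It is invertible at each of these zeros, by Proposition \ref{index} if $\lambda>0$ and by \cite{K,CGNT} if $\lambda=0$.

Let $u$ be a positive radial solution at $\lambda_0>0$. The implicit function theorem continues it to a $C^1$ curve $u_\lambda$ on a maximal interval $(\lambda_1,\lambda_0]$ with $\lambda_1\ge0$. Along the curve,
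\[
\frac d{d\lambda}I_\lambda(u_\lambda)=\frac14\int_{\R^3}\phi_{u_\lambda}u_\lambda^2\,dx>0 .
\]
For $p>3$, \eqref{energy} then bounds $u_\lambda$ in $H^1$. For $p=3$ it bounds $\|u_\lambda\|_{L^2}$, and the $H^1$ bound follows from
\[
\|\nabla u_\lambda\|_{L^2}^2\le\|u_\lambda\|_{L^3}^3\le C\|\nabla u_\lambda\|_{L^2}^{3/2}\|u_\lambda\|_{L^2}^{3/2}.
\]
Since $\|u_\lambda\|_{H^1}^2\le\|u_\lambda\|_{L^p}^p$, the curve stays away from zero. By the compactness of $H^1_r\subset L^s$, $2<s<6$, it accumulates at a nontrivial zero of $\mathcal F(\lambda_1,\cdot)$. The implicit function theorem at that zero shows that $\lambda_1=0$ and that the curve extends to $[0,\lambda_0]$.

Two such curves coincide at $\lambda=0$ by Kwong's theorem \cite{K}. The set where they coincide is open and closed, so they coincide at $\lambda_0$. This proves uniqueness. It also shows that the set of $\lambda\ge0$ admitting a positive radial solution is an interval $[0,\lambda_*)$ with $\lambda_*>0$. By (R1), $\lambda_*=\infty$ if $p>3$. By (R2), $\lambda_*\le\frac14$ if $p=3$. Part (iii) follows from Proposition \ref{index}.
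\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
Put $\varepsilon=c^{-2}$. For $(\varepsilon,u)$ near $(0,u_\infty)$ in $\R\times H^1_r$, the second equation of \eqref{kgm} has a unique solution $\Phi\in D^{1,2}$, which depends smoothly on $(\varepsilon,u)$. Insert it in the first equation and replace $|u|^{p-2}u$ by $u_+^{p-1}$. We obtain a $C^1$ equation in $H^{-1}$, whose linearization at $(0,u_\infty)$ is invertible on radial functions by Theorem \ref{main1}. The implicit function theorem gives $u_c$ with $\|u_c-u_\infty\|_{H^1}=O(\varepsilon)$.

For any solution of \eqref{kgm} we have $-(mc^2-\mu)/q\le\Phi\le0$ (see \cite{JS}). So the potential in the first equation is at least $2m\mu-\mu^2/c^2$, and $u_c>0$ by the maximum principle. This proves (i). The same implicit function argument with $|u|^{p-2}u$ shows that $u_c$ is the only radial solution of \eqref{kgm} in a fixed neighborhood of $u_\infty$.

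Now let $v_c$ be nontrivial radial solutions of \eqref{kgm}, bounded in $H^1$ along a sequence $c\to\infty$. They stay away from zero by the lower bound on the potential. Testing the second equation gives
\[
\|\Phi_{v_c}+qm\phi_{v_c}\|_{D^{1,2}}=O(c^{-2})
\]
(see \cite[Appendix]{JS}). So $v_c$ is a bounded Palais--Smale sequence for \eqref{nsp} in $H^1_r$. A subsequence converges in $H^1$ to a nontrivial radial solution $v$ of \eqref{nsp}, and the actions converge as well. If the $v_c$ are positive, then $v=u_\infty$ by Theorem \ref{main1}. Hence $v_c=u_c$ for large $c$, which proves (ii).

Finally let $p>3$, and let $\mathcal I_c$ be the action of \eqref{kgm}. Suppose that, along a sequence $c\to\infty$, there are nontrivial radial solutions $v_c\ne\pm u_c$ with $\mathcal I_c(v_c)\le\mathcal I_c(u_c)$. The Nehari and Pohozaev identities give (see \cite[Section 2]{JS})
\[
\frac{5p-12}2\,\mathcal I_c(v_c)\ge\int_{\R^3}(p-3)|\nabla v_c|^2+\frac{p-2}2\Big(2m\mu-\frac{\mu^2}{c^2}\Big)v_c^2\,dx .
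\]
So $v_c$ is bounded, and the action of its limit $v$ is at most that of $u_\infty$. Radial ground states of \eqref{nsp} exist and have one sign, so by Theorem \ref{main1} they are $\pm u_\infty$. Thus $v=\pm u_\infty$, and then $v_c=\pm u_c$ for large $c$. This contradiction proves (iii).
\end{proof}

\appendix
\section{Basic estimates}

We keep the notation of Section \ref{prel}. Put $f=ru$, so that $f''=(V-W)f$.

\begin{lem}\label{tail}
Let $K(r)=\int_r^\infty\big(f(t)/f(r)\big)^2\,\frac{dt}t$. Then
\[
\theta\le1+\sqrt Y,\qquad gyK\le1-y,\qquad \frac1K\le Y+\frac{11}6 .
\]
\end{lem}

\begin{proof}
On $[r,\infty)$ we have $f''\le V(r)f$, so $f(t)\ge f(r)e^{-\sqrt{V(r)}(t-r)}$ by the comparison principle. This gives the first bound. The second follows from \eqref{G} and \eqref{ell}. Finally, $K\ge\int_0^\infty e^{-s}(2\sqrt Y+s)^{-1}ds$. Since $\int_0^\infty e^{-s}\frac{6-s}5\,ds=1$, the Cauchy--Schwarz inequality gives
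\[
\frac1K\le\int_0^\infty e^{-s}(2\sqrt Y+s)\Big(\frac{6-s}5\Big)^2ds=\frac{52\sqrt Y+18}{25}\le Y+\frac{11}6 .\qedhere
\]
\end{proof}

\begin{lem}\label{core}
Let $1\le n\le\frac32$ and $M(y)=\frac13(1+y+y^2)$. Then for every $r>0$,
\[
\frac1g\le M(y)\,z^{-2/n}+\frac{2\theta_+}{\bX}.
\]
\end{lem}

\begin{proof}
Multiply $-\Delta u=(W-V)u$ by $u^{1-n}$ and integrate over the ball of radius $r$. The gradient term has a favorable sign, so
\[
\int_0^rt^2u^2\,dt\le\int_0^rt^2Vu^{2-n}\,dt+\theta ru^{2-n}.
\]
By Young's inequality, $Vu^{2-n}\le\frac n2V^{2/n}+(1-\frac n2)u^2$. By concavity of $G$, we have $V(t)\le V(r)(1-y+yr/t)$ for $t\le r$. As $\frac2n\le2$,
\[
\int_0^rt^2u^2\,dt\le r^3V(r)^{2/n}\int_0^1x^2\Big(1-y+\frac yx\Big)^2dx+\frac2n\theta ru^{2-n}.
\]
The integral on the right equals $M(y)$. Divide by $r^3u^2$.
\end{proof}

\begin{lem}\label{hump}
Let $1\le n\le\frac32$ and $z(r_a)=1$. Suppose that $f$ is strictly increasing on $[r_a,R]$ and decreasing on $[R,\infty)$, for some $R>r_a$. Then, at $r_a$,
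\[
\frac1K\le1+0.19\sqrt{\bY}\quad\text{if }\bY\le36,\qquad \frac1K\le\frac{2.14}6\sqrt{\bY}\quad\text{if }\bY\ge36 .
\]
\end{lem}

\begin{proof}
Let $\xi=f/f(r_a)$, and write $\xi(R)=1/\cos\alpha$ with $0<\alpha<\frac\pi2$. Since $n\ge1$ and $G$ increases, on $[r_a,\infty)$ we have
\[
z\le\xi^n\le1+\tfrac n2\tan^2\alpha .
\]
Therefore $\xi''\ge-\omega^2\xi$, where $\omega=\sqrt{nV(r_a)/2}\,\tan\alpha$. It follows that $\xi(t)\ge\xi(R)\cos\omega(t-R)$ for $t\ge r_a$ with $|t-R|\le\frac\pi{2\omega}$. In particular $d=R-\frac\alpha\omega-r_a\ge0$.

Put $S=\sin\alpha$, $C=\cos\alpha$ and $L=\alpha+\frac\pi2$. On $[R-\frac\alpha\omega,R+\frac\pi{2\omega}]$, the square of this cosine has integral $N=(L+SC)/(2\omega C^2)$. Its center of mass is at distance at most $L/(2\omega)$ from the left endpoint. Also $\xi\ge1$ on $[r_a,r_a+d]$. By Jensen's inequality,
\[
K\ge\frac d{r_a+d}+\frac N{r_a+d+L/(2\omega)}\ge\min\Big\{1,\frac N{r_a+L/(2\omega)}\Big\}.
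\]
That is, $1/K\le\max\{1,\Pi(\sqrt{\bY})\}$, where
\[
\Pi(x)=\frac{\sqrt2\,SC\,x+LC^2}{L+SC}.
\]
The function $\Pi$ is affine and $0\le\Pi(0)\le1$. So it suffices to prove $\Pi(6)\le2.14$, which follows from $6.35\,SC\le L(1.14+S^2)$. We have $L\ge1.57+S$ and $SC\le S-\frac12S^3$. The claim thus reduces to
\[
4.175S^3+1.57S^2-5.21S+1.789\ge0\qquad\text{on }[0,1].
\]
This cubic attains its minimum at $S=0.53\ldots$, where its value exceeds $0.08$.
\end{proof}

\end{document}
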